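\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\IR}{\mathbb R}
\newcommand{\IN}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\Ra}{\Rightarrow}
\newcommand{\T}{\mathcal T}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The weak topology determines a Banach space up to finite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two Banach spaces are {\em weakly homeomorphic} if they are homeomorphic in their weak topologies. For weakly homeomorphic Banach spaces $X,Y$ we prove that one of them is isomorphic to a closed subspace of finite codimension in the other. If $X$ is reflexive or isomorphic to its hyperplanes, then $X$ and $Y$ are isomorphic. In particular, the spaces $\ell_p$ are pairwise not weakly homeomorphic, and Hilbert spaces are characterized up to isomorphism by their weak topology. The proof shows that the least modulus of continuity of the function $\phi\circ h$, where $h:X\to Y$ is weakly continuous, depends linearly on the functional $\phi\in Y^*$.
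\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the topological classification of Banach spaces carrying the weak topology. All Banach spaces are real, and no separability is assumed.

For a Banach space $X$ we write $X_w$ for $X$ with its weak topology. It is a function space over a $\sigma$-compact space: $X_w$ consists of the linear functions in $C_p(X^*)$, where $X^*$ has the weak$^*$ topology and $C_p$ stands for continuous functions with the topology of pointwise convergence.

Banach spaces $X$ and $Y$ will be called
\begin{itemize}
\item {\em isomorphic} if there is a linear homeomorphism $X\to Y$;
\item {\em isomorphic up to finite dimension} if one of them is isomorphic to a closed subspace of finite codimension in the other;
\item {\em weakly homeomorphic} if $X_w$ is homeomorphic to $Y_w$;
\item {\em sequentially weakly homeomorphic} if there is a bijection $X\to Y$ which preserves weakly convergent sequences and their limits in both directions.
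\end{itemize}
These notions are related by the obvious implications
$$\mbox{isomorphic $\Ra$ weakly homeomorphic $\Ra$ sequentially weakly homeomorphic}.$$

The norm topology retains almost nothing of the linear structure, see \cite{Kadec}.

\begin{theorem}[Kadec]
All infinite-dimensional separable Banach spaces are homeomorphic in the norm topology.
\end{theorem}

The classification of weak topologies was studied by Banakh \cite{Ban}, who solved its sequential version for spaces with separable duals. A special case of his result reads as follows.

\begin{theorem}[Banakh]\label{t:Banakh}
All infinite-dimensional separable reflexive Banach spaces are sequentially weakly homeomorphic.
\end{theorem}

The weak topology of an infinite-dimensional Banach space is not sequential, so this leaves open the following problem.

\begin{problem}\label{prob}
Which Banach spaces are weakly homeomorphic? In particular, are all infinite-dimensional separable reflexive Banach spaces weakly homeomorphic?
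\end{problem}

Some properties are known to be determined by the space $X_w$. For instance, $X$ is reflexive if and only if $X_w$ is $\sigma$-compact. Rigidity under {\em uniform} homeomorphisms was studied in \cite{MV}. Recent work has compared weak and pointwise topologies. Answering a question of Krupski \cite{Kru}, Kania and K\c akol \cite{KK} proved that for an infinite compact space $K$ the space $C_p(K)$ is not homeomorphic to a Banach space with the weak topology, and Krupski and Marciszewski \cite{KM} generalized this result. As far as we know, no two infinite-dimensional separable reflexive spaces have been distinguished by their weak topologies, not even $\ell_2$ and $\ell_3$.

Our answer to Problem~\ref{prob} is that the weak topology remembers essentially the whole isomorphic type.

\begin{theorem}\label{t:main}
Let $X,Y$ be Banach spaces. The statements
\begin{enumerate}
\item $X$ and $Y$ are isomorphic,
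\item $X$ and $Y$ are weakly homeomorphic,
\item $X$ and $Y$ are isomorphic up to finite dimension
\end{enumerate}
satisfy $(1)\Ra(2)\Ra(3)$. If $X$ is reflexive, then $(1)\Leftrightarrow(2)$. If $X$ is isomorphic to its closed hyperplanes, then $(1)\Leftrightarrow(2)\Leftrightarrow(3)$.
\end{theorem}

The spaces $c_0$, $\ell_p$, $L_p[0,1]$, and $C(K)$ for infinite metrizable compact $K$ are isomorphic to their hyperplanes, and $c_0$ and the spaces $\ell_p$ are pairwise non-isomorphic (see \cite{AK}). This gives the following two corollaries.

\begin{corollary}
Let $X$ be a Hilbert space, or one of the spaces $c_0$, $\ell_p$, $L_p[0,1]$ with $1\le p\le\infty$, or $C(K)$ for a metrizable compact space $K$. A Banach space is weakly homeomorphic to $X$ if and only if it is isomorphic to $X$.
\end{corollary}

\begin{corollary}
The spaces $c_0$ and $\ell_p$, $1\le p\le\infty$, are pairwise not weakly homeomorphic.
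\end{corollary}

The implication $(2)\Ra(3)$ of Theorem~\ref{t:main} cannot be reversed.

\begin{example}
Gowers and Maurey \cite{GM} constructed an infinite-dimensional separable reflexive Banach space $X$ which is isomorphic to none of its proper subspaces. The spaces $X$ and $X\oplus\IR$ are isomorphic up to finite dimension, but they are not isomorphic. By Theorem~\ref{t:main}, the space $X_w$ is not homeomorphic to $X_w\times\IR$.
\end{example}

Theorem~\ref{t:main} is derived in Section~\ref{s:main} from a structure theorem for arbitrary weakly continuous maps. By an {\em operator} we mean a bounded linear operator.

\begin{theorem}\label{t:structure}
Let $X,Y$ be Banach spaces and $h:X_w\to Y_w$ be a continuous map. There are a weak neighborhood $U$ of zero in $X$, a finite-dimensional space $\T$ of operators from $X$ to $Y$, and a constant $K$ such that for every $x\in U$ some $T_x\in\T$ satisfies
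$$\|T_x\|\le K\quad\mbox{and}\quad\|h(x)-T_xx\|\le K.$$
\end{theorem}

The proof has a parallel in the idea that Banakh and Wang \cite[\S5]{BW} used to establish the Lusin property of function spaces over $\sigma$-compact metrizable spaces. They attach to a continuous function its {\em least} modulus of continuity. Admitting a given modulus is a closed condition in the pointwise topology, and minimality makes the modulus unique. We prove analogous facts for the functions $\phi\circ h$, $\phi\in Y^*$. Here a modulus is a finite tuple of functionals on $X$, and the quantity to be minimized is its rank. Section~\ref{s:moduli} deals with closedness and Section~\ref{s:least} with uniqueness. In Section~\ref{s:linear} we show that uniqueness forces the least modulus to be linear in $\phi$.

Sorting functionals by the size of the neighborhoods that control them is a familiar method in $C_p$-theory, see \cite{Oku}, \cite{Mar}, \cite{Kru}. The passage from subspaces to additive maps in Claim~\ref{cl:add} imitates the classical proof of the fundamental theorem of projective geometry. Lemma~\ref{l:BU} adapts Borsuk's proof of the invariance of dimension.

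One case of Problem~\ref{prob} is not settled here.

\begin{problem}
Let $X$ be a non-reflexive Banach space which is not isomorphic to its hyperplanes. Is every Banach space weakly homeomorphic to $X$ isomorphic to $X$, and not just up to finite dimension?
\end{problem}

\section{Moduli of weak continuity}\label{s:moduli}

In Sections~\ref{s:moduli}--\ref{s:linear} we fix Banach spaces $X,Y$ and a continuous map $h:X_w\to Y_w$. The closed unit ball of a Banach space $E$ is denoted by $B_E$. Baire category notions always refer to the norm topology.

The letters $\Sigma,\Gamma$ denote finite-dimensional subspaces of $X^*$, and $\Sigma_\perp$ is the common kernel of the functionals in $\Sigma$. A functional vanishes on $\Sigma_\perp$ if and only if it belongs to $\Sigma$.

For a tuple $\xi=(\xi_1,\dots,\xi_m)$ in $X^*$ let $[\xi]$ be its linear span, and put
$$U_\xi=\{x\in X:|\xi_i(x)|<1\mbox{ for all }i\},\qquad \rk_\Sigma\xi=\dim([\xi]+\Sigma)-\dim\Sigma.$$
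Thus $\rk_\Sigma\xi$ is the dimension of the span of the restrictions $\xi_i{\restriction}\Sigma_\perp$. It does not increase when $\Sigma$ is enlarged. The concatenation of tuples $\xi,\eta$ is written $(\xi,\eta)$.

For $\Phi=(\phi_1,\dots,\phi_k)\in(Y^*)^k$ put
$$|\Phi|_\xi=\sup\{|\phi_j(h(x))|:x\in U_\xi,\ j\le k\}\in[0,\infty].$$
This quantity is subadditive and absolutely homogeneous in $\Phi$. We call the tuple $\xi$
\begin{itemize}
\item a {\em modulus} of $\Phi$ if $|\Phi|_\xi<\infty$;
\item an {\em $m$-modulus} of $\Phi$, where $m\in\IN$, if $\xi$ has at most $m$ entries, each of norm $\le m$, and $|\Phi|_\xi\le m$.
\end{itemize}
Every $\Phi$ has a modulus, because $h$ is continuous at zero. Every modulus is an $m$-modulus for all large $m$. Appending zero entries to $\xi$ changes neither $U_\xi$ nor $\rk_\Sigma\xi$.

Let $M^k_\Sigma(m,l)$ be the set of all $\Phi\in(Y^*)^k$ that have an $m$-modulus $\xi$ with $\rk_\Sigma\xi\le l$.

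\begin{lemma}\label{l:closed}
The functions $(\Phi,\xi)\mapsto|\Phi|_\xi$ and $\xi\mapsto\rk_\Sigma\xi$ are weak$^*$ lower semicontinuous on $(Y^*)^k\times(X^*)^m$ and $(X^*)^m$, respectively. The sets $M^k_\Sigma(m,l)$ are closed.
\end{lemma}

\begin{proof}
The inequality $|\Phi|_\xi\le c$ says that for every $x\in X$ either $\max_i|\xi_i(x)|\ge1$ or $\max_j|\phi_j(h(x))|\le c$. This is a weak$^*$ closed condition. The inequality $\rk_\Sigma\xi\le l$ says that all minors of order $l+1$ of all matrices $(\xi_i(z_j))$ with $z_j\in\Sigma_\perp$ vanish, which is also a weak$^*$ closed condition. So $M^k_\Sigma(m,l)$ is the projection of a weak$^*$ closed set along the weak$^*$ compact factor $(mB_{X^*})^m$.
\end{proof}

The next lemma says that the indispensable part of the $m$-moduli of a given tuple is confined to one finite-dimensional space. It uses the continuity of $h$ at all points.

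\begin{lemma}\label{l:confine}
Suppose that $\rk_\Sigma\xi\ge l$ for every modulus $\xi$ of $\Phi$. Then for each $m\in\IN$ there is $\Gamma\supset\Sigma$ such that
$$\rk_\Gamma\xi\le\rk_\Sigma\xi-l\quad\mbox{for every $m$-modulus $\xi$ of $\Phi$}.$$
\end{lemma}

\begin{proof}
We may assume that $l\ge1$. Suppose that for every $\Gamma\supset\Sigma$ some $m$-modulus $\xi^\Gamma$ violates the inequality. Let $\sigma$ be a basis of $\Sigma$ consisting of unit vectors, and put $\zeta^\Gamma=(\xi^\Gamma,\sigma)$ and $r=\dim\Sigma+l-1$. Then
$$\dim([\zeta^\Gamma]\cap\Gamma)=\dim\Sigma+\rk_\Sigma\xi^\Gamma-\rk_\Gamma\xi^\Gamma\le r.$$

Let $A_\Gamma$ be the intersection of $\Gamma$ with the absolutely convex hull of the entries of $\zeta^\Gamma$. It is a compact subset of $mB_{X^*}$ whose span has dimension at most $r$. Among the bases of this span contained in $A_\Gamma$ choose one with the largest absolute value of the determinant, and extend it by zeros to a tuple $\eta^\Gamma$ of length $r$. By Cramer's rule,
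\begin{equation}\label{e:cramer}
A_\Gamma\subset\Big\{\sum_{j\le r}c_j\eta^\Gamma_j:|c_j|\le1\Big\}.
\end{equation}
Direct the spaces $\Gamma$ by inclusion, and let $\eta$ be a weak$^*$ cluster point of the bounded net $(\eta^\Gamma)$. The entries of $\sigma$ belong to every $A_\Gamma$, so \eqref{e:cramer} gives $\Sigma\subset[\eta]$ in the limit. Hence $\rk_\Sigma\eta\le r-\dim\Sigma<l$. We obtain a contradiction by showing that $(r+1)\eta$ is a modulus of $\Phi$.

Take $x\in U_{(r+1)\eta}$ and a weak neighborhood $V$ of $x$. Choose $\Gamma$ such that $x+\Gamma_\perp\subset V$ and $x\in U_{(r+1)\eta^\Gamma}$. By \eqref{e:cramer}, we have $|a(x)|<1$ for all $a\in A_\Gamma$.

Suppose that $x+\Gamma_\perp$ misses $U_{\zeta^\Gamma}$. Then the affine subspace $\{(\zeta^\Gamma_i(x'))_i:x'\in x+\Gamma_\perp\}$ of a finite power of $\IR$ misses the open unit cube. Separating these two sets, we find scalars $c_i$ with $\sum_i|c_i|=1$ such that the functional $a=\sum_ic_i\zeta^\Gamma_i$ is $\ge1$ on $x+\Gamma_\perp$. Being bounded below on this coset, $a$ vanishes on $\Gamma_\perp$. So $a\in A_\Gamma$ and $a(x)\ge1$, which is impossible.

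Thus $V$ meets the set $U_{\zeta^\Gamma}\subset U_{\xi^\Gamma}$, on which $|\phi_j\circ h|\le m$ for all $j$. Since $V$ was arbitrary and $\phi_j\circ h$ is weakly continuous, $|\phi_j(h(x))|\le m$. Hence $|\Phi|_{(r+1)\eta}\le m$.
\end{proof}

\section{The least modulus and its uniqueness}\label{s:least}

The closed sets $M^1_{\{0\}}(m,m)$, $m\in\IN$, cover $Y^*$, so one of them has nonempty interior. Let $n\ge0$ be the {\em least} integer such that $M^1_\Sigma(m,n)$ has nonempty interior for some $\Sigma$ and $m$.

\begin{lemma}\label{l:select}
There are $\Sigma_0$, $m_0\in\IN$ and tuples $\xi(\phi)\in(m_0B_{X^*})^{m_0}$, $\phi\in Y^*$, such that
$$|\phi|_{\xi(\phi)}\le m_0\|\phi\|\quad\mbox{and}\quad\rk_{\Sigma_0}\xi(\phi)\le n\quad\mbox{for all }\phi\in Y^*.$$
\end{lemma}

\begin{proof}
Let $\psi_0+\delta B_{Y^*}\subset M^1_\Sigma(m,n)$ with $\delta>0$, and let $\eta$ be an $m$-modulus of $\psi_0$. Put $\Sigma_0=\Sigma+[\eta]$ and take $m_0\ge\max\{2m,2m/\delta\}$. For $\phi\ne0$ choose an $m$-modulus $\xi$ of $\psi_0+\delta\phi/\|\phi\|$ with $\rk_\Sigma\xi\le n$, and let $\xi(\phi)$ be the tuple $(\xi,\eta)$ extended by zeros. Then $|\phi|_{\xi(\phi)}\le2m\|\phi\|/\delta$ and $\rk_{\Sigma_0}\xi(\phi)\le n$. Finally, put $\xi(0)=0$.
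\end{proof}

Fix these objects. A tuple $\Phi\in(Y^*)^k$ will be called {\em $\Sigma$-generic} if $\rk_\Sigma\xi\ge kn$ for every modulus $\xi$ of $\Phi$.

\begin{lemma}\label{l:generic}
For every $k\in\IN$ and every $\Sigma$:
\begin{enumerate}
\item the $\Sigma$-generic tuples form a residual subset of $(Y^*)^k$;
\item if $\phi\in Y^*$ is $\Sigma$-generic, then the tuple $(\phi,\Phi)$ is $\Sigma$-generic for residually many $\Phi\in(Y^*)^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tuples that are not $\Sigma$-generic form the union of the closed sets $M^k_\Sigma(m,kn-1)$, $m\in\IN$. So (1) for $k=1$ follows from the minimality of $n$.

Assume (1) for some $k$ and all $\Sigma$, and let $\phi$ be $\Sigma$-generic. For $m\in\IN$ let $\Gamma_m$ be the space given by Lemma~\ref{l:confine} for $\phi$, $l=n$ and $m$. Residually many $\Phi\in(Y^*)^k$ are $\Gamma_m$-generic for all $m$. For such $\Phi$, a modulus $\xi$ of $(\phi,\Phi)$ is a modulus of $\Phi$ and an $m$-modulus of $\phi$ for some $m$. Hence
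$$\rk_\Sigma\xi\ge n+\rk_{\Gamma_m}\xi\ge(k+1)n.$$
This proves (2) for $k$. It follows that the $\Sigma$-generic tuples are dense in $(Y^*)^{k+1}$. As they form a $G_\delta$-set, we get (1) for $k+1$.
\end{proof}

\begin{lemma}\label{l:unique}
There are $\Sigma_1\supset\Sigma_0$ and residual sets $G_k\subset(Y^*)^k$, $k\in\{1,2\}$, with the following properties, where $Z=(\Sigma_1)_\perp$.
\begin{enumerate}
\item For each $\Phi\in G_k$, the restrictions to $Z$ of all moduli $\xi\in(m_0B_{X^*})^{km_0}$ of $\Phi$ with $\rk_{\Sigma_0}\xi\le kn$ span one and the same subspace of $Z^*$. This subspace has dimension $kn$.
\item There is a $\Sigma_1$-generic $\phi_0\in Y^*$ such that $(\phi_0,\psi)\in G_2$ for residually many $\psi\in Y^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\in\{1,2\}$ fix a $\Sigma_0$-generic tuple $\Theta_k\in(B_{Y^*})^k$. By Lemma~\ref{l:confine}, there is $\Sigma_1\supset\Sigma_0$ such that for both values of $k$
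\begin{equation}\label{e:drop}
\rk_{\Sigma_1}\zeta\le\rk_{\Sigma_0}\zeta-kn\quad\mbox{for every $4m_0$-modulus $\zeta$ of $\Theta_k$}.
\end{equation}
Let $G_k$ be the set of all $\Phi\in(Y^*)^k$ such that $\Phi$ and all tuples $\Theta_k+\Phi/j$, $j\in\IN$, are $\Sigma_1$-generic. It is residual by Lemma~\ref{l:generic}(1).

(1) Let $\xi,\xi'$ be two such moduli of $\Phi\in G_k$. Choose $j$ so large that the entries of $\Phi/j$ have norm $\le1$ and both $|\Phi/j|_\xi$ and $|\Phi/j|_{\xi'}$ are at most $m_0$. Put
$$\Psi=(\psi_1,\dots,\psi_k)=\Theta_k+\Phi/j,\qquad\eta=(\xi(\psi_1),\dots,\xi(\psi_k)).$$
Then $|\Psi|_\eta\le2m_0$, so $(\xi,\eta)$ is a $4m_0$-modulus of $\Theta_k=\Psi-\Phi/j$. Since $\rk_{\Sigma_0}(\xi,\eta)\le2kn$, inequality \eqref{e:drop} gives $\rk_{\Sigma_1}(\xi,\eta)\le kn$. On the other hand, $\rk_{\Sigma_1}\xi\ge kn$ and $\rk_{\Sigma_1}\eta\ge kn$, because $\Phi$ and $\Psi$ are $\Sigma_1$-generic. Therefore the restrictions of $\xi$ and of $\eta$ span the same $kn$-dimensional subspace of $Z^*$. The same holds for $\xi'$ and $\eta$.

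(2) Let $\theta$ be the first entry of $\Theta_2$. Choose $\phi_0$ so that $\phi_0$ and all functionals $\theta+\phi_0/j$, $j\in\IN$, are $\Sigma_1$-generic, and apply Lemma~\ref{l:generic}(2) to each of them.
\end{proof}

\section{Linearity of the least modulus}\label{s:linear}

We keep the notation of Lemma~\ref{l:unique}. For $\phi\in Y^*$ let $S(\phi)\subset Z^*$ be the span of the restrictions to $Z$ of the entries of $\xi(\phi)$. Then $\dim S(\phi)\le n$.

\begin{lemma}\label{l:linear}
There are operators $T_1,\dots,T_n:X\to Y$ and a residual set $G\subset Y^*$ such that
$$[\xi(\psi)]\subset[T_1^*\psi,\dots,T_n^*\psi]+\Sigma_1\quad\mbox{for all }\psi\in G.$$
\end{lemma}

\begin{proof}
If $n=0$, then $[\xi(\psi)]\subset\Sigma_0$ for all $\psi$. So assume that $n\ge1$.

The concatenation of any two of the tuples $\xi(\phi)$, $\xi(\psi)$, $\xi(\phi+\psi)$ is a modulus of the pair $(\phi,\psi)$. By Lemma~\ref{l:unique}(1), for $(\phi,\psi)\in G_2$ the spaces $S(\phi)$, $S(\psi)$, $S(\phi+\psi)$ are $n$-dimensional and
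\begin{equation}\label{e:three}
S(\phi)\oplus S(\psi)=S(\phi)\oplus S(\phi+\psi)=S(\psi)\oplus S(\phi+\psi).
\end{equation}
Consider the residual set
$$G=\{\psi\in Y^*:(\phi_0,\psi)\in G_2,\ \psi\in G_1,\ \psi+\phi_0\in G_1\},$$
and fix a basis $e_1,\dots,e_n$ of $S(\phi_0)$. For $\psi\in G$ we have $e_i\in S(\psi)\oplus S(\psi+\phi_0)$ by \eqref{e:three}. Hence there is a unique
$$\lambda_i(\psi)\in S(\psi)\quad\mbox{with}\quad\lambda_i(\psi)+e_i\in S(\psi+\phi_0).$$
Since the sums in \eqref{e:three} are direct, the functionals $\lambda_i(\psi)$, $i\le n$, form a basis of $S(\psi)$, and the functionals $\lambda_i(\psi)+e_i$ form a basis of $S(\psi+\phi_0)$.

\begin{claim}\label{cl:cont}
If a bounded net $(\psi_\alpha)$ in $G$ converges weak$^*$ to $\psi\in G$, then $\lambda_i(\psi_\alpha)\to\lambda_i(\psi)$ pointwise on $Z$.
\end{claim}

\begin{proof}
It is enough to show that every such net has a subnet with this property. So we may assume that $\xi(\psi_\alpha)\to\xi$ and $\xi(\psi_\alpha+\phi_0)\to\xi'$ in the weak$^*$ topology. By Lemmas~\ref{l:closed} and \ref{l:select}, the tuples $\xi$ and $\xi'$ are moduli of $\psi$ and $\psi+\phi_0$ with $\rk_{\Sigma_0}\le n$. By Lemma~\ref{l:unique}(1), their restrictions to $Z$ span $S(\psi)$ and $S(\psi+\phi_0)$, respectively.

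From these restrictions select a basis $u_1,\dots,u_n$ of $S(\psi)$ and a basis $u_{n+1},\dots,u_{2n}$ of $S(\psi+\phi_0)$. Let $u_j^\alpha$ be the restrictions of the corresponding entries of $\xi(\psi_\alpha)$ and $\xi(\psi_\alpha+\phi_0)$. Choose $z_1,\dots,z_{2n}\in Z$ such that the matrix $(u_j(z_k))$ is invertible. The matrices $(u_j^\alpha(z_k))$ converge to it, so they are eventually invertible. From then on, $u^\alpha_1,\dots,u^\alpha_n$ is a basis of $S(\psi_\alpha)$ and $u^\alpha_{n+1},\dots,u^\alpha_{2n}$ is a basis of $S(\psi_\alpha+\phi_0)$.

Write $e_i=\sum_jc_j^\alpha u_j^\alpha=\sum_jc_ju_j$. Evaluating at the points $z_k$, we see that $c^\alpha_j\to c_j$. Therefore
$$\lambda_i(\psi_\alpha)=-\sum_{j\le n}c_j^\alpha u_j^\alpha\;\longrightarrow\;-\sum_{j\le n}c_ju_j=\lambda_i(\psi).\qedhere$$
\end{proof}

\begin{claim}\label{cl:add}
If $\psi,\psi',\psi+\psi'\in G$, then $\lambda_i(\psi+\psi')=\lambda_i(\psi)+\lambda_i(\psi')$.
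\end{claim}

\begin{proof}
Residually many pairs $(\psi,\psi')$ satisfy the following conditions (for the last one, use Lemma~\ref{l:generic}(2)):
\begin{itemize}
\item $\psi,\psi',\psi+\psi'\in G$;
\item the pairs $(\psi,\psi')$, $(\psi+\phi_0,\psi')$, $(\psi,\psi'+\phi_0)$ belong to $G_2$;
\item the triple $(\phi_0,\psi,\psi')$ is $\Sigma_1$-generic.
\end{itemize}
Such pairs are dense, so by Claim~\ref{cl:cont} it suffices to treat them. The last condition, applied to the modulus $(\xi(\phi_0),\xi(\psi),\xi(\psi'))$, shows that the sum $S(\phi_0)+S(\psi)+S(\psi')$ is direct.

By \eqref{e:three}, we can write $\lambda_i(\psi+\psi')=u+u'$ with $u\in S(\psi)$ and $u'\in S(\psi')$. Again by \eqref{e:three},
$$u+u'+e_i\in S(\psi+\psi'+\phi_0)\subset S(\psi+\phi_0)+S(\psi').$$
Hence $u+u'+e_i=\sum_jc_j(\lambda_j(\psi)+e_j)+v'$ for some scalars $c_j$ and some $v'\in S(\psi')$. The components in $S(\phi_0)$ show that $c_i=1$ and $c_j=0$ for $j\ne i$. The components in $S(\psi)$ then give $u=\lambda_i(\psi)$. Symmetrically, $u'=\lambda_i(\psi')$.
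\end{proof}

\begin{claim}\label{cl:op}
For each $i\le n$ there is an operator $T_i:Z\to Y$ with $\lambda_i(\psi)=\psi\circ T_i$ for all $\psi\in G$.
\end{claim}

\begin{proof}
We omit the index $i$. For $\phi\in Y^*$ put
$$L\phi=\lambda(\psi+\phi)-\lambda(\psi),\quad\mbox{where }\psi\in G\cap(G-\phi).$$
If $\chi,\chi+\phi,\chi-\psi\in G$, then Claim~\ref{cl:add} gives
$$\lambda(\chi+\phi)=\lambda(\chi-\psi)+\lambda(\psi+\phi)\quad\mbox{and}\quad\lambda(\chi)=\lambda(\chi-\psi)+\lambda(\psi).$$
So $\chi$ yields the same value of $L\phi$ as $\psi$. For a given $\psi$ the admissible $\chi$ form a residual set, and hence $L\phi$ does not depend on $\psi$. Choosing $\psi$ with $\psi,\psi+\phi,\psi+\phi+\phi'\in G$, we see that $L(\phi+\phi')=L\phi+L\phi'$. By Claim~\ref{cl:add}, the map $L$ extends $\lambda$.

Fix $z\in Z$ and put $\ell(\phi)=(L\phi)(z)$. If $\|\phi_j\|\to0$, choose $\psi\in G$ with $\psi+\phi_j\in G$ for all $j$. Then $\ell(\phi_j)\to0$ by Claim~\ref{cl:cont}. So the additive function $\ell$ is a bounded linear functional on $Y^*$.

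Now let a bounded net $(\phi_\alpha)$ converge weak$^*$ to zero. Fix $\psi\in G$ and choose $\psi_{\alpha,j}\in G$ with $\|\psi_{\alpha,j}-\psi-\phi_\alpha\|<1/j$. The net $(\psi_{\alpha,j})$, ordered coordinatewise, is bounded and converges weak$^*$ to $\psi$. By Claim~\ref{cl:cont}, $\ell(\psi_{\alpha,j})\to\ell(\psi)$, and hence $\ell(\phi_\alpha)\to0$. Thus $\ell$ is weak$^*$ continuous on bounded sets. By the Banach--Dieudonn\'e theorem, $\ell$ is the evaluation at some point $Tz\in Y$.

The map $T:Z\to Y$ is linear, and $\phi\circ T=L\phi\in Z^*$ for every $\phi\in Y^*$. By the uniform boundedness principle, $T$ is bounded.
\end{proof}

Since $Z$ has finite codimension, each $T_i$ extends to an operator on $X$. For $\psi\in G$ the restrictions of the functionals $T_i^*\psi$ to $Z$ span $S(\psi)$. As a functional vanishing on $Z$ lies in $\Sigma_1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:structure}]
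Let $\sigma$ be a basis of $\Sigma_1$, and put $\zeta(\phi)=(\sigma,T_1^*\phi,\dots,T_n^*\phi)$. The sets
$$D_N=\{\phi\in Y^*:|\phi|_{N\zeta(\phi)}\le N\},\quad N\in\IN,$$
are closed by Lemma~\ref{l:closed}. If $\psi\in G$, then $U_{N\zeta(\psi)}\subset U_{\xi(\psi)}$ for all large $N$ by Lemma~\ref{l:linear}. So the sets $D_N$ cover $G$, and one of them contains a ball $\psi_0+\delta B_{Y^*}$ with $\delta>0$.

Put $U=U_{2N\zeta(\psi_0)}$ and take $x\in U$. If $\|\phi\|\le\delta$ and $|\phi(T_ix)|\le1/(2N)$ for all $i$, then $x$ lies in both $U_{N\zeta(\psi_0+\phi)}$ and $U_{N\zeta(\psi_0)}$. Hence $|\phi(h(x))|\le2N$. By homogeneity, the constant $K_0=\max\{2N/\delta,4N^2\}$ satisfies
$$|\phi(h(x))|\le K_0\big(\|\phi\|+\max_i|\phi(T_ix)|\big)\quad\mbox{for all }\phi\in Y^*.$$
The right-hand side is the support function of the convex set
$$K_0B_Y+\Big\{\sum_ia_iT_ix:\sum_i|a_i|\le K_0\Big\},$$
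which is closed, being the sum of a closed set and a compact set. By the Hahn--Banach theorem, $h(x)$ belongs to this set. It remains to let $\T$ be the span of $T_1,\dots,T_n$ and to put $K=K_0(1+\sum_i\|T_i\|)$.
\end{proof}

\section{Approximation by a single operator}\label{s:single}

The first lemma of this section is a known fact about locally linearly dependent operators (see \cite{BS}). We include its short proof.

\begin{lemma}\label{l:sep}
Let $\T$ be a finite-dimensional space of operators from $X$ to $Y$ which contains no nonzero operator of finite rank. Then every subspace $X_1\subset X$ of finite codimension contains a point $x_0$ such that $Tx_0\ne0$ for all nonzero $T\in\T$.
\end{lemma}

\begin{proof}
Choose $x_0\in X_1$ for which the space $\T x_0$ has the largest dimension $r$, and let $R_1x_0,\dots,R_rx_0$ with $R_j\in\T$ be a basis of this space. Let $T\in\T$ and $Tx_0=0$. Suppose that $Tx\notin\T x_0$ for some $x\in X_1$. Then for small $t\ne0$ the $r+1$ vectors $R_j(x_0+tx)$, $j\le r$, and $t^{-1}T(x_0+tx)=Tx$ are linearly independent, contrary to the choice of $x_0$. So $T(X_1)\subset\T x_0$. Thus $T$ has finite rank, and $T=0$.
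\end{proof}

\begin{lemma}\label{l:single}
Let $h:X_w\to Y_w$ be continuous, $W$ be a weak neighborhood of zero in $X$, and $\e>0$. There are a nonempty weakly open set $V\subset W$, an operator $T:X\to Y$ and a constant $K$ such that $\|h(x)-Tx\|\le K+\e\|x\|$ for all $x\in V$.
\end{lemma}

\begin{proof}
Take $U,\T,K$ and $T_x$ from Theorem~\ref{t:structure}. We may assume that $U$ is weakly open and $U\subset W$. Let $\mathcal F$ be the subspace of finite rank operators in $\T$. The function $x\mapsto\sup\{\|Fx\|:F\in\mathcal F,\ \|F\|\le1\}$ is bounded on a weak neighborhood of zero. So, after shrinking $U$ and increasing $K$, we may replace $\T$ by a complement of $\mathcal F$ in $\T$. Then $\T$ contains no nonzero operator of finite rank.

The set $U$ contains a subspace of finite codimension. Taking a large multiple of the point given by Lemma~\ref{l:sep}, we find $x_0\in U$ such that
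$$\|Rx_0\|\ge\frac{3K}{\e}\|R\|\quad\mbox{for all }R\in\T.$$
Put $T=T_{x_0}$. It suffices to show that $\|T_x-T\|\le\e$ for all $x$ in some weak neighborhood of $x_0$.

Otherwise there is a net $(x_\alpha)$ in $U$ converging weakly to $x_0$ such that the operators $T_{x_\alpha}$ converge to some $T'\in\T$ with $\|T'-T\|\ge\e$. Expanding these operators in a basis of $\T$, we see that $T_{x_\alpha}x_\alpha\to T'x_0$ weakly. Also $h(x_\alpha)\to h(x_0)$ weakly. Since balls are weakly closed, $\|h(x_0)-T'x_0\|\le K$. Hence $3K\le\|(T'-T)x_0\|\le2K$, which is a contradiction, as we may assume $K>0$.
\end{proof}

\section{Injective maps on reflexive spaces}\label{s:BU}

We use the Borsuk--Ulam theorem in the following form: if $D$ is a symmetric convex body in a $d$-dimensional space, then every odd continuous map from the boundary of $D$ to a normed space of dimension less than $d$ has a zero.

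\begin{lemma}\label{l:BU}
Let $X$ be reflexive and $f:X_w\to Y_w$ be continuous and injective. Let $A:X_1\to Y_1$ be an isomorphism between closed subspaces of finite codimension in $X$ and $Y$. Suppose that there are $x_0\in X$ and $\delta,K>0$ such that
$$\|f(x_0+s+z)-Az\|\le K+\tfrac12\|Az\|\quad\mbox{for all $s\in\delta B_X$ and $z\in X_1$}.$$
Then $\codim X_1\le\codim Y_1$.
\end{lemma}

\begin{proof}
Suppose that $\codim X_1>\codim Y_1$, and let $E$ be a complement of $X_1$ in $X$. For $s\in\delta B_E$ and $z\in X_1$ put
$$F(s,z)=\tfrac12\big(f(x_0+s+z)-f(x_0-s-z)\big).$$
The map $F$ is odd and weakly continuous, and $\|F(s,z)-Az\|\le K+\frac12\|Az\|$. Let $\rho=4K+1$.

Take a closed subspace $N\subset Y_1$ of finite codimension, and let $q:Y\to Y/N$ be the quotient map. There is an odd continuous map $\beta:Y_1/N\to Y_1$ with $q\beta(u)=u$ and $\|\beta(u)\|\le\frac32\|u\|$. Indeed, near each point of the unit sphere of $Y_1/N$ the map $q$ has an affine right inverse with values of norm $<\frac32$. Glue these by a partition of unity on the sphere, take the odd part, and extend it homogeneously.

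On the convex body $D=\delta B_E\times\rho B_{Y_1/N}$ consider the odd continuous map
$$\tilde F(s,u)=qF(s,A^{-1}\beta(u))\in Y/N.$$
It satisfies $\|\tilde F(s,u)-u\|\le K+\frac34\|u\|$, so it has no zero with $\|u\|=\rho$. The dimension of $D$ is $\codim X_1+\dim(Y_1/N)>\dim(Y/N)$. By the Borsuk--Ulam theorem, $\tilde F$ has a zero on the boundary of $D$. This gives $s_N\in E$ and $z_N\in X_1$ with
$$\|s_N\|=\delta,\qquad\|Az_N\|\le\tfrac32\rho,\qquad F(s_N,z_N)\in N.$$

Direct the subspaces $N$ by reverse inclusion. Then $F(s_N,z_N)\to0$ weakly. Since $E$ is finite-dimensional and $X_1$ is reflexive, the bounded net $(s_N,z_N)$ has a weak cluster point $(s,z)$ with $\|s\|=\delta$. Then $F(s,z)=0$, that is, $f(x_0+s+z)=f(x_0-s-z)$. As $s+z\ne0$, this contradicts the injectivity of $f$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

The implication $(1)\Ra(2)$ holds because operators are weakly continuous. If $X$ is isomorphic to its closed hyperplanes, then it is isomorphic to all its closed subspaces of finite codimension and to all spaces $X\oplus\IR^k$. So in this case $(3)\Ra(1)$. Two implications remain.
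\smallskip

$(2)\Ra(3)$ Let $h:X_w\to Y_w$ be a homeomorphism and $g=h^{-1}$. After a translation, $h(0)=0$. By Theorem~\ref{t:structure}, there are $C\ge1$ and a weak neighborhood $U'$ of zero in $Y$ such that $\|g(y)\|\le C(1+\|y\|)$ for all $y\in U'$. Apply Lemma~\ref{l:single} to $h$, $W=g(U')$ and $\e=1/(8C)$. We obtain a nonempty weakly open set $V\subset X$, an operator $T$ and a constant $K$ such that
\begin{equation}\label{e:two}
\|h(x)-Tx\|\le K+\e\|x\|\quad\mbox{and}\quad\|x\|\le C(1+\|h(x)\|)\quad\mbox{for all }x\in V.
\end{equation}
Fix $x_0\in V$. Choose $\delta>0$ and a closed subspace $X_1\subset X$ of finite codimension with $x_0+\delta B_X+X_1\subset V$.

\begin{claim}\label{cl:below}
For every $z\in X_1$ we have $\|z\|\le2C\|Tz\|$.
\end{claim}

\begin{proof}
By \eqref{e:two}, the point $x=x_0+tz$ satisfies $\|x\|\le C(1+K+\|Tx\|)+\frac18\|x\|$. Divide by $t$ and let $t\to\infty$.
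\end{proof}

So $Y_1=T(X_1)$ is closed in $Y$, and $T$ maps $X_1$ isomorphically onto $Y_1$.

The set $V'=\{x\in V:\dist(x-x_0,X_1)<1\}$ is weakly open, and hence $h(V')$ is a weak neighborhood of $y_0=h(x_0)$. Choose $\delta'>0$ and a closed subspace $Y_2\subset Y$ of finite codimension with $y_0+\delta'B_Y+Y_2\subset h(V')$. For $s\in\delta'B_Y$ and $w\in Y_2$ the point $x=g(y_0+s+w)$ lies in $V'$, so some $z\in X_1$ satisfies $\|x-z\|\le\|x_0\|+1$. Together with \eqref{e:two}, this gives a constant $K_1$, independent of $s$ and $w$, such that
\begin{equation}\label{e:inv}
\|g(y_0+s+w)-z\|\le K_1\quad\mbox{and}\quad\|w-Tz\|\le K_1+\e\|z\|.
\end{equation}

\begin{claim}\label{cl:codim}
The subspace $Y_1$ has finite codimension in $Y$.
\end{claim}

\begin{proof}
For $w\in Y_2$ and $z$ as in \eqref{e:inv}, Claim~\ref{cl:below} gives $\|z\|\le2C(\|w\|+K_1)+\frac14\|z\|$. So $\|z\|\le3C(\|w\|+K_1)$ and $\dist(w,Y_1)\le K_1+\frac38(\|w\|+K_1)$. Applying this to large multiples of $w$, we get $\dist(w,Y_1)\le\frac38\|w\|$ for all $w\in Y_2$.

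Hence every functional $\phi$ in the unit ball of the annihilator $Y_1^\perp$ satisfies
$$\dist(\phi,Y_2^\perp)=\|\phi{\restriction}Y_2\|\le\tfrac38.$$
Since $Y_2^\perp$ is finite-dimensional, the unit ball of $Y_1^\perp$ is covered by finitely many sets of diameter at most $\frac45$. By Riesz's lemma, $Y_1^\perp$ is finite-dimensional.
\end{proof}

Let $k=\codim X_1$ and $l=\codim Y_1$. Then $X$ is isomorphic to $X_1\oplus\IR^k$ and $Y$ is isomorphic to $X_1\oplus\IR^l$. This proves (3).
\smallskip

$(2)\Ra(1)$ Assume that $X$ is reflexive, and keep the above notation. By (3), the space $Y$ is also reflexive. It is enough to show that $k=l$.

By \eqref{e:two} and Claim~\ref{cl:below}, there is a constant $K_2$ such that
$$\|h(x_0+s+z)-Tz\|\le K_2+\e\|z\|\le K_2+\tfrac14\|Tz\|\quad\mbox{for all $s\in\delta B_X$ and $z\in X_1$}.$$
Lemma~\ref{l:BU}, applied to $h$ and $T{\restriction}X_1$, gives $k\le l$.

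By Claim~\ref{cl:codim}, we may replace $Y_2$ by $Y_2\cap Y_1$ and so assume that $Y_2\subset Y_1$. Let $d=\dim(Y_1/Y_2)$, and let $A$ be the restriction of $(T{\restriction}X_1)^{-1}$ to $Y_2$. Then $A$ is an isomorphism of the subspace $Y_2$, of codimension $l+d$ in $Y$, onto a closed subspace of codimension $k+d$ in $X$. For $s,w,z$ as in \eqref{e:inv}, Claim~\ref{cl:below} gives
$$\|Aw-z\|\le2C\|w-Tz\|\le2CK_1+\tfrac14\|z\|.$$
Hence $\|z\|\le\frac43(\|Aw\|+2CK_1)$. It follows that for some constant $K_3$
$$\|g(y_0+s+w)-Aw\|\le K_3+\tfrac13\|Aw\|\quad\mbox{for all $s\in\delta'B_Y$ and $w\in Y_2$}.$$
Lemma~\ref{l:BU}, applied to $g$ and $A$, gives $l+d\le k+d$. Therefore $k=l$, and the spaces $X$ and $Y$ are isomorphic. \qed

\end{document}
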